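\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\pd}{\partial}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Finite Type and Polyharmonic Surfaces in $\RR^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study surfaces in $\RR^3$ whose position vector is annihilated by a polynomial $P(\Delta)$ in the Laplacian of the induced metric. If $P(0)\ne0$ we show that the surface is part of a round sphere. This proves B.-Y. Chen's conjecture that spheres are the only compact surfaces of finite type in $\RR^3$. If $P(t)=t^k$ we show that the surface is minimal. This proves Maeta's $k$-harmonic conjecture for surfaces in $\RR^3$, for every $k$. Both results are local, and are obtained by continuing the surface analytically along its complex null curves.
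\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Submanifolds of finite type were introduced by B.-Y. Chen in the late 1970s, see \cite{Ch84}. Let $x:M\to\RR^3$ be a smooth immersion of a connected surface, and let $\Delta$ be the Laplacian of the induced metric. The surface has \emph{finite type} if
\[
x=c+x_1+\cdots+x_k,\qquad \Delta x_i=\lambda_ix_i,
\]
with $c$ constant and the $x_i$ nonconstant. It has \emph{null} finite type if some $\lambda_i$ vanishes, which cannot happen when $M$ is compact. The surface is \emph{$k$-harmonic}, or \emph{polyharmonic}, if $\Delta^kx=0$. Each of these conditions has the form
\begin{equation}\label{eq:main}
P(\Delta)(x-c)=0
\end{equation}
for a polynomial $P$. Since $\Delta$ depends on $x$ the equation is nonlinear, and it is overdetermined, being three equations for one unknown function. Minimal surfaces, spheres and circular cylinders are the known solutions.

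Chen conjectured in 1987 that round spheres are the only compact surfaces of finite type in $\RR^3$, see \cite{Ch87} and \cite[Conjecture 1]{Ch91}. The conjecture has been checked for special classes, among them tubes, quadrics and cyclides of Dupin. Related classifications exist for ruled surfaces and for surfaces of null $2$-type. These results are surveyed in \cite{Ch14}. Our first theorem makes no assumption on the shape of the surface, the number of eigenvalues or their values.

\begin{theorem}\label{thm:main1}
Let $x:M\to\RR^3$ be a smooth immersion of a connected surface.
\begin{enumerate}
\item If \eqref{eq:main} holds for a polynomial with $P(0)\neq0$, then $x(M)$ is an open subset of a round sphere.
\item If $M$ is compact without boundary and of finite type, then $x(M)$ is a round sphere.
\end{enumerate}
\end{theorem}

Maeta \cite{Mae12} conjectured that $k$-harmonic submanifolds of Euclidean space are minimal. The case $k=2$ is Chen's biharmonic conjecture. It was proved for surfaces in $\RR^3$ by Chen and by Jiang (see \cite{Ch14}), and recently for all hypersurfaces (see Fu, Hong and Yang \cite{FHY26}) and for surfaces of any codimension (Wang \cite{Wan26}). For every $k\ge3$, however, Fu, Luo and Yang \cite{FLY26} found nonminimal $k$-harmonic hypersurfaces of each dimension $n\ge3$. They left open the case of surfaces in $\RR^3$, which is decided by our second theorem.

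\begin{theorem}\label{thm:main2}
For every $k\geq1$, a $k$-harmonic surface in $\RR^3$ is minimal.
\end{theorem}

No completeness is assumed. This result is proved in a complex form as Theorem~\ref{thm:poly}, and the complex form is an ingredient in the proof of Theorem~\ref{thm:main1}. The two theorems do not cover polynomials having both zero and nonzero roots, so the following part of \cite[Conjecture 1.A]{Ch14} remains.

\begin{question}
Is every nonminimal surface of null finite type in $\RR^3$ part of a circular cylinder?
\end{question}

In complexified isothermal coordinates $(z,w)$, equation \eqref{eq:main} becomes a Goursat problem with constraints. Wang \cite{Wan26} also works in these coordinates with differential algebra, and his paper is the closest to ours in method. He starts from the harmonicity of the mean curvature vector and separates variables, which we cannot do here. We show instead that polyharmonic solutions extend to product domains, and that the constraints determine the evolution in $z$ by an ordinary differential equation. The singularities of this equation turn out to be incompatible with a bound of Schottky type. For Theorem~\ref{thm:main1} we observe that a solution far from the origin looks polyharmonic, and deduce that $x\cdot x$ is bounded on an affine variety. Several techniques are borrowed: Zalcman's rescaling \cite{Zal75}, Robinson's asymptotic field, logarithmic derivative estimates from Nevanlinna theory \cite{Hay64}, and Bott's vanishing argument \cite{Bot70}.

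Section~\ref{sec:back} sets up the equations and collects standard tools. Section~\ref{sec:cont} treats continuation from a pair of characteristics, and Section~\ref{sec:ode} derives the ordinary differential equation. Theorem~\ref{thm:main2} is proved in Section~\ref{sec:poly}. Section~\ref{sec:far} contains estimates for surfaces far from the origin, and Section~\ref{sec:proof} completes the proof of Theorem~\ref{thm:main1}. Appendix~\ref{sec:app} analyzes the one-variable equations that arise by rescaling. The letters $C,c$ denote positive constants which may change from line to line.

\section{Background Results}\label{sec:back}

\subsection{Complex surfaces}
We write $a\cdot b$ for the bilinear product on $\CC^3$ and $|a|$ for the Hermitian norm. For $\eps\in\CC$, an \emph{$\eps$-surface} is a triple of holomorphic $\CC^3$-valued functions $y,v,u$ of $(z,w)$ such that $u\not\equiv0$, $\rho:=y\cdot v\not\equiv0$, and
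\begin{equation}\label{eq:surf}
y\cdot y=v\cdot v=u\cdot y=u\cdot v=0,\qquad y_w=\rho u,\qquad v_z=\eps\rho u.
\end{equation}
The coordinates $z$ and $w$ may be changed separately, with $y\,dz$ and $v\,dw$ transforming as forms. Put
\[
D=\rho^{-1}\pd_z\pd_w,\qquad u_j=D^ju .
\]
Let $P$ be monic of degree $k\ge1$. The surface has \emph{type $P$} if $P(D)u=0$, and is \emph{polyharmonic} if $D^ku=0$. The group $\SO(3,\CC)$ acts on $\eps$-surfaces, as do the rescalings $(y,v,u,\eps)\mapsto(ay,bv,u/b,b\eps/a)$. Both preserve polyharmonicity.

A real solution of \eqref{eq:main} is analytic in isothermal coordinates, by elliptic regularity. Put $w=\bar z$, $y=x_z$ and $v=x_w$. Then $\Delta=2D$, the mean curvature vector is $u=Dx$, and we obtain a $1$-surface unless $x$ is minimal. Surfaces with $\eps=0$ occur as limits.

\subsection{Invariants}
Let $H^2=u\cdot u$ and put
\[
\alpha=\frac{\rho_z}\rho,\quad\beta=\frac{\rho_w}\rho,\quad p=\frac{H_z}H,\quad\gamma=\frac{H_w}H,\quad\omega=v_w\cdot u,\quad e=\eps\rho H^2,\quad m=\frac{y_z\cdot u}{\rho H^2}.
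\]
The frame $f_-=y/\rho$, $f_0=u$, $f_+=H^2v$ satisfies
\begin{equation}\label{eq:frame}
\begin{aligned}
\pd_wf_-&=f_0-\beta f_-,&\pd_wf_0&=\gamma f_0-f_+-\omega f_-,&\pd_wf_+&=(\beta+2\gamma)f_++\omega f_0,\\
\pd_zf_-&=mf_0,&\pd_zf_0&=pf_0-mf_+-ef_-,&\pd_zf_+&=2pf_++ef_0,
\end{aligned}
\end{equation}
with compatibility conditions
\begin{equation}\label{eq:GC}
\beta_z=m\omega-e,\qquad\omega_z=p\omega+\gamma e,\qquad m_w=p-(\beta+\gamma)m.
\end{equation}
We set
\[
R=(\beta,\omega,\omega\gamma),\qquad K=\beta_z=(\log\rho)_{zw}.
\]
Both $R$ and $e$ are holomorphic wherever $\rho\ne0$, because $\omega$ is $H$ times a holomorphic function.

Under a change of $z$, the quantities $\beta,\gamma,\omega$ have weight $0$ and $e,m,p,\rho$ have weight $1$. For $f$ of weight $j$ put $\nabla f=f_z-j\alpha f$. When $\omega\not\equiv0$, an \emph{invariant} is a homogeneous polynomial in $e$, $\omega^{-1}$ and the derivatives of $\beta,\gamma,\omega$ under $\pd_w$ and $\nabla$. For $P\ne t^k$ we also allow $\rho$. Invariants are closed under $\pd_w$ and $\nabla$. They include $m$, $p$ and the components of $\rho^ju_j$ in the frame. We call a surface \emph{trivial} if $e=m=0$. In that case the frame is independent of $z$.

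\begin{lemma}\label{lem:flat}
Let $S$ be a polyharmonic $\eps$-surface.
\begin{enumerate}
\item If $\eps\ne0$, then $\omega\not\equiv0$.
\item If $\omega\not\equiv0$ and $R_z\equiv0$, then $S$ is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\omega\equiv0$, then $H=H(z)$ by \eqref{eq:GC}, and $T=v/\rho$ is independent of $w$. Modulo functions of $z$ times $T$, which $D$ annihilates, we find $u_j=(-\eps H^2)^ju\neq0$.

(2) If $e=0$ then $m=0$ by \eqref{eq:GC}, so suppose $e\ne0$. As $K=0$ we may take $\rho=1$. Then $H=H_1(z)H_2(w)$, $m=e/\omega$ and $p=-\gamma m$. Now \eqref{eq:GC} gives $\omega=cH_2^4$ and $c(H_1^{-2})'=-\eps(H_2^{-2})'$. So either $H$ is constant, in which case $Du=-2eu$, or $H$ is a multiple of $(zw)^{-1/2}$ after a translation. In the second case $H^{-1}(f_0+2wf_+-2w\omega f_-)$ is a constant vector by \eqref{eq:frame}. Its product with $u$ is $H$, which no power of $D$ annihilates.
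\end{proof}

\subsection{The scalar system}\label{sec:scalar}
Identify $\CC^3$ with the quadratic polynomials $f(X)$ in such a way that $(X-g)^2\cdot f=f(g)$. After a generic rotation,
\[
y=Y(X-g)^2,\qquad v=V(X-h)^2,\qquad u=U(X-g)(X-h).
\]
With $\kappa=h-g$, $A=Y_w/Y$ and $B=V_z/V$, the equations \eqref{eq:surf} read
\begin{equation}\label{eq:sc}
\rho=YV\kappa^2,\quad Y_w=\rho U,\quad V_z=\eps\rho U,\quad g_w=\tfrac12A\kappa,\quad h_z=-\tfrac12B\kappa .
\end{equation}
They imply
\begin{gather}
\kappa_{zw}+\tfrac12(A\kappa)_z+\tfrac12(B\kappa)_w=0,\label{eq:sc2}\\
e=-\tfrac12AB,\qquad\omega=Ah_w/\kappa=\tfrac12A(\beta-V_w/V),\qquad H^2=-A^2Y/(2\rho V).\label{eq:sc3}
\end{gather}
In particular $R$ is a polynomial in derivatives of $\log\rho$, $\log Y$ and $\log V$.

The \emph{scalar system} for nonzero $(\rho,Y,V)$ consists of \eqref{eq:sc2}, the linear dependence of $Y_w$ and $V_z$ over $\CC$, and the equations
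\[
P(D)\big(F\rho^{-1}(X-g)(X-h)\big)=0\qquad(F=Y_w,\ V_z).
\]
Expand the last equations in the basis $(X-g)^2$, $(X-g)(X-h)$, $(X-h)^2$. The system then becomes polynomial in $\rho$ and the derivatives of $\log\rho,\log Y,\log V$, and $\rho$ itself is absent when $P=t^k$. A solution with $A\ne0$ defines an $\eps$-surface. So does one with $B\ne0$, after exchanging $z$ and $w$. If $A=B=0$, then $g=g(z)$, $h=h(w)$ and $K=2g'h'/\kappa^2$, whence Liouville's equation
\begin{equation}\label{eq:liou}
\mathcal E(K):=KK_{zw}-K_zK_w+K^3=0 .
\end{equation}

\subsection{Differential algebra and function theory}

\begin{theorem}[Ritt \cite{Rit50}; see also \cite{PPR22}]\label{thm:ritt}
Consider differential polynomials over $\CC$ in finitely many unknowns and derivations.
\begin{enumerate}
\item If $f$ vanishes on all local analytic solutions of a system, then a power of $f$ lies in the differential ideal generated by the system.
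\item Radical differential ideals satisfy the ascending chain condition.
\end{enumerate}
\end{theorem}

We apply this to the structure equations of a surface, with $\omega^{-1}$ as an additional unknown. At any point we may choose $z$ so that $\alpha$ vanishes on the line $w=\mathrm{const}$. This removes $\alpha$ from the resulting identities. Hence, if an invariant $g$ vanishes on all surfaces on which given invariants $f_i$ vanish, then a power of $g$ is a homogeneous combination of derivatives of the $f_i$ with invariant coefficients.

The next estimate follows from the Poisson--Jensen formula on complex lines.

\begin{lemma}\label{lem:log}
{\rm (Logarithmic derivatives)}
Let $0.7\le s<s'\le1$ and $N\geq2$. Let $f$ be holomorphic on the bidisc of radius $s'$, with $|f|\le N$ there and $|f|\ge1/N$ at some point of the bidisc of radius $0.6$. For each multi-index $I$ there is $\eta>0$ such that on the bidisc of radius $s$
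\[
\|\pd^If/f\|_{L^\eta}\le C\big((s'-s)^{-1}\log N\big)^C .
\]
\end{lemma}

We also use the usual iteration principle. If a bounded function on $[s_0,s_1]$ satisfies
\begin{equation}\label{eq:iter}
M(s)\le C_1(s'-s)^{-C}M(s')^{1-c}\qquad(s<s'),
\end{equation}
then $M(s_0)\ll\big(C_1(s_1-s_0)^{-C}\big)^{1/c}$.

\section{Continuation from the Characteristics}\label{sec:cont}

\subsection{The Goursat problem}
The \emph{$z$-data} of a surface of type $P$ are $y(z,0)$ and the $u_j(z,0)$. The \emph{$w$-data} are $v(0,w)$ and the $u_j(0,w)$. They determine the surface through
\begin{equation}\label{eq:volt}
\begin{gathered}
y=y(z,0)+\int_0^w\rho u\,dw,\qquad v=v(0,w)+\eps\int_0^z\rho u\,dz,\qquad\rho=y\cdot v,\\
u_j=u_j(z,0)+u_j(0,w)-u_j(0,0)+\int_0^z\!\!\int_0^w\rho u_{j+1}\,dw\,dz\qquad(j<k),
\end{gathered}
\end{equation}
where $u_k$ is a fixed combination of $u_0,\dots,u_{k-1}$. The contraction principle gives the following.

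\begin{lemma}\label{lem:local}
Let the data be holomorphic on convex sets of diameters $l_1,l_2$, with $|y|\le a$, $|v|\le b$ and $|u_j|\le Q$, where $Q\ge1$. If $Q\max(al_1,bl_2)\le c$, then the surface extends to the product of these sets, with bounds $2a$, $2b$ and $4Q$.
\end{lemma}

On the $z$-axis $v$ solves a linear equation, and so does $y$ on the $w$-axis. Hence the surface extends to a neighborhood of the axes as far as its data do. Normalize $z$ by $\rho(z,0)=1$. The \emph{$z$-leaf} is the universal cover of the Riemann domain of all analytic continuations of the $z$-data.

\subsection{Zeros of the metric}

\begin{proposition}\label{prop:zeros}
On a surface of type $P$ with $y,v,u_j$ holomorphic, the zero set of $\rho$ is a union of lines $z=\mathrm{const}$ and $w=\mathrm{const}$.
\end{proposition}

\begin{proof}
Otherwise we may assume that $\rho$ vanishes on $r:=z+w=0$, and work at a generic point of this curve. Neither $y$ nor $v$ vanishes on the curve, because $y_w=(y\cdot v)u$ and $v_z=\eps(y\cdot v)u$. So we may take $Y$ and $V$ to be units. Then $\kappa$ vanishes to some order $n\geq1$, and $g_w,h_z=O(r^{3n})$ by \eqref{eq:sc}. If $g$ were constant on the curve, this would give $\kappa=O(r^{3n+1})$. Thus we can arrange that the leading homogeneous parts of $g,h,\rho,U$ at the point are $z,-w,r^2,r^l$ for some $l\ge0$.

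Let $D_0=r^{-2}\pd_z\pd_w$. Since all $u_j$ are holomorphic, all $D_0^j(r^l)$ and $D_0^j(r^lzw)$ are polynomials. But
\[
D_0r^i=i(i-1)r^{i-4},\qquad D_0(r^izw)=i(i-1)r^{i-4}zw+(i+1)r^{i-2}.
\]
The coefficients are nonnegative for $i\geq0$, and an exponent congruent to $2$ or $3$ modulo $4$ is never annihilated. One of $l$ and $l-2$ is such an exponent, so a pole appears.
\end{proof}

\subsection{Absence of blow-up}

\begin{theorem}\label{thm:prod}
{\rm (Product domains)}
Suppose that the data of a polyharmonic $\eps$-surface continue to simply connected Riemann domains $\cX_1$ and $\cX_2$, with $\rho\ne0$ on the axes. Then the surface extends to $\cX_1\times\cX_2$, and $\rho\neq0$ there.
\end{theorem}

\begin{proof}
The last assertion follows from Proposition~\ref{prop:zeros}. We may assume that $\eps\in\{0,1\}$ and that both domains are the unit disc. Fix $n\geq1$ and let $\mu\le1$ be maximal such that the surface is holomorphic where
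\[
d:=\mu-|z|^{2n}-|w|^{2n}>0 .
\]
It suffices to prove $\mu=1$, so suppose $\mu<1$. The surface is holomorphic near the axes, and away from them $\pd_z$ and $\pd_w$ are transverse to the boundary. The \emph{order} of $f$ is the infimum of the $\nu\geq0$ with $f=O(d^{-\nu})$. Each radial integration in \eqref{eq:volt} gains one power of $d$. If $y,v,u_j$ were all bounded, Lemma~\ref{lem:local} would extend them across the boundary.

We rescale as follows. Let $G$ have order greater than $\nu>0$. Take $\eta_i\to0$, and let $p_i$ maximize $|G|(d-\eta_i)^\nu$ on $\{d>\eta_i\}$. The maxima $m_i$ tend to infinity. So $\ell_i=d(p_i)-\eta_i\to0$, and we may assume that $p_i$ tends to a boundary point off the axes. Center the coordinates at $p_i$ and dilate them by factors comparable to $\ell_i$, so that
\[
(d-\eta_i)/\ell_i=1+\re r+O\big(\ell_i(|z|^2+|w|^2)\big),\qquad r=z+w,\quad\sigma=w-z .
\]
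Then $G/|G(p_i)|$ subconverges to a nonzero function bounded by $(1+\re r)^{-\nu}$. By Liouville's theorem the limit depends only on $r$, and it is not a polynomial.

\emph{Case 1: $\rho$ has finite order.} Since $u_k=0$, so do $y$, $v$ and the $u_j$. If $\eps=1$, put $G=\rho u=x_{zw}$, where $dx=y\,dz+v\,dw$. Its order exceeds $1$. Otherwise $\rho$ would have order $0$, and \eqref{eq:volt} would bound the $u_j$ and then $y$ and $v$. If $\eps=0$, put $G=\rho u_1=u_{zw}$. Its order exceeds $2$. Otherwise $u$ would have order $0$, and $y_w=(y\cdot v)u$ would bound $y$, hence $\rho$ and the $u_j$. Rescale with $\nu>1$, respectively $\nu>2$.

Fix a free ultrafilter. For sequences $c_i=O(\ell_i^{-C})$ put $|c|_*=\lim|c_i|^{-1/\log\ell_i}$. Modulo those with $|c|_*=0$, these sequences form a non-archimedean field. Our functions are $O(\ell_i^{-C})$ for $|r|\le\frac14$ and $|\sigma|\le c\ell_i^{-1/2}$. So they define power series $f=\sum f_{ab}r^a\sigma^b$ over this field with
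\[
\|f\|:=\sup|f_{ab}|_*\exp(b/2)<\infty .
\]
The norm is multiplicative, $\|f_r\|\le\|f\|$, and $\|f_\sigma\|<\|f\|$ for $f\neq0$. After a generic rotation the series $\rho,Y,V$ are nonzero, because $G$ is. Divide them by constants to make their norms $1$, and pass to the residue field of the field of fractions. We obtain a solution of the polyharmonic scalar system that depends on $r$ alone.

Suppose $\eps=0$. Then $V$ reduces to a constant. Integration gives $u\ll m_i(d-\eta_i)^{2-\nu}$, so $\|\pd_r^aU\|=\|U\|$ for all $a$. Thus the reduction of $U$ is not a polynomial.

Suppose $\eps=1$. Then $y,v\ll m_i(d-\eta_i)^{1-\nu}$, and in the same way the reduction of $Y$ is not a polynomial. Cauchy's inequality on tangential discs of radius $c(d-\eta_i)^{1/2}$ shows that a complex tangential derivative of $y$ or $v$ is $O(m_i(d-\eta_i)^{1/2-\nu})$. Integrating radially, we see that $x_w-x_z$ is smaller than $x_z$ by a power of $\ell_i$. So $V$ and $Y$ have the same reduction.

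Now apply Proposition~\ref{prop:A}, which holds in any differential field of characteristic zero by Theorem~\ref{thm:ritt}. It gives two possibilities. Either $\rho$ reduces to a polynomial, and then $D^kU=0$ makes $U$ a polynomial, and also $Y$ when $\eps=1$. Or else $\eps=0$ and $U$ reduces to a constant. Both are contradictions.

\emph{Case 2: $\rho$ has infinite order.} Let $J$ be maximal with $u_J\not\equiv0$, and let $U_j$ be the leading coefficient of $u_j$ after a generic rotation. If $\eps=0$ then $J\ge1$, as in Case 1. The function $U_J$ is a sum of a function of $z$ and a function of $w$, so it is holomorphic on the unit bidisc. Let $n_0$ bound its order of vanishing on $\{d\geq0\}$. Rescale with $G=\rho$ and $\nu=n_0+4$.

Put $a_i=|\rho(p_i)|\ell_i^2\ge\ell_i^{2-\nu}$. Let $b_i\gg\ell_i^{n_0}$ be the maximum of $|U_J|$ on the $\ell_i$-ball about $p_i$. On the radial rectangles below a fixed compact subset of $\{\re r>-1\}$, induction in \eqref{eq:volt} gives
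\[
U_{J-j}\ll a_i^jb_i\big((d-\eta_i)/\ell_i\big)^{n_0}.
\]
The data are negligible since $a_ib_i\to\infty$. By dominated convergence the normalized $U_{J-j}$ converge. The limit of $U_J$ is a nonzero polynomial, and the others are obtained from it by multiplying by the limit of $\rho$ and integrating from infinity. The same holds for $Y$, and for $V$ when $\eps=1$. When $\eps=0$, $V$ tends to a constant.

These limits are polynomials in $\sigma$. Letting $\sigma\to\infty$ replaces them by their leading coefficients, and gives a solution of the scalar system in $r$ with $V=Y$ or $V=1$. Here $\rho$ decays, and if $V=1$ then $U''\ne0$ because $J\ge1$. This contradicts Proposition~\ref{prop:A}.
\end{proof}

\section{An Ordinary Differential Equation for the Data}\label{sec:ode}

Throughout this section $S$ is an $\eps$-surface of type $P$ with $\omega\not\equiv0$. We assume that $\eps\ne0$, or that $S$ is polyharmonic and nontrivial.

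\subsection{Waves}
A \emph{strip} is the restriction of $(y,v,u)$ to a line $z=\mathrm{const}$. Its affine parameter is $\tau=\int\rho\,dw$. A \emph{wave} along a strip is a pair $(\dot y,\dot u)$ such that
\[
\dot y\cdot y=\dot u\cdot v=0,\qquad\dot y_w=\rho\dot u+(\dot y\cdot v)u,
\]
and $\dot u$ is a nonzero polynomial in $\tau$ of degree less than $k$. It is a first order deformation of the strip that fixes $v$. A \emph{relation} of $S$ is a polynomial identity among the $w$-derivatives of $\beta,\gamma,\omega$ that holds on $S$ for every choice of $w$. A wave is \emph{tangent} if it satisfies the linearization of every relation.

\begin{proposition}\label{prop:waves}
A generic strip of $S$ carries no tangent wave.
\end{proposition}

\begin{proof}
Suppose the contrary. By \eqref{eq:sc3} we may use $w=h$ as coordinate on a strip. Put $\theta=\kappa\sqrt Y$. Then \eqref{eq:sc} gives $\theta_w=\sqrt Y$ and
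\begin{equation}\label{eq:strip}
y=\big(\theta_w(X-w)+\theta\big)^2,\quad\tau_w=V\theta^2,\quad U=\frac{2\theta_w\theta_{ww}}{\tau_w},\quad u_X\big|_{X=w}=\frac{2\theta_{ww}}{V\theta}.
\end{equation}
Write a wave as $\dot u=\dot u(\tau;X)$, and put $\varphi=\theta^2(\dot\theta/\theta)_w$. This is nonzero because $\dot u\ne0$. Varying \eqref{eq:strip}, and the equation $u|_{X=g}=0$, we obtain
\begin{equation}\label{eq:wave}
\dot u(\tau;h)=0,\qquad2\varphi_\tau=\dot u_X(\tau;h),\qquad2\varphi\,g_\tau=\dot u(\tau;g).
\end{equation}
So $h$ is algebraic over $\CC(\tau)$ of degree at most $2$, and the strip depends on finitely many constants.

Consider the jets at $\tau=0$ of the strips of $S$, moved by all rotations, rescalings and affine changes of $\tau$. Their Zariski closure $\cS$ has dimension bounded independently of the order of the jets. For a high order, a dense open subset of $\cS$ is therefore a manifold of germs of strips, and tangent waves are tangent vectors to it. The existence of a tangent wave is a rank condition. Hence $\cS$ has a rational vector field consisting of waves.

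\emph{Step 1: the ends of a strip.} Follow an integral curve of this field, with parameter $t$. In the coordinate $w=h$, the function $V(w)$ is independent of $t$. The function $\Gamma=\pd_t\log\tau_w=2\theta_t/\theta$ is algebraic in $w$, and
\begin{equation}\label{eq:theta}
\theta^2=2\varphi/\Gamma_w .
\end{equation}
Thus $\Gamma$ is nonconstant and has a pole at some place, lying over $w=w_0(t)$. If $w_0$ were independent of $t$, the Puiseux expansion of $\tau_w$ would show that $\Gamma$ is bounded there. So $w_0'\ne0$.

By \eqref{eq:wave} and \eqref{eq:theta} at one fixed value of $t$, the function $V=\tau_w/\theta^2$ continues, without zeros, along every path that avoids a certain countable set. For generic $t$ it is therefore a holomorphic unit at the place. With $r=w-w_0$, we get $\theta^2\asymp\tau_w$ and $\theta\asymp r^n$ for some rational $n$.

We claim that $\tau=\infty$ at the place. Otherwise $\pd_t(\theta_{ww}/\theta)=\frac12V\dot u_X$ is bounded. As $w_0'\ne0$, this forces $\theta_{ww}/\theta$ to be bounded, so $\theta=\theta_0+\theta_1r+O(r^2)$. If $\theta_0\ne0$, then $\Gamma$ is bounded. If $\theta_0=0$, then $\tau-\tau_0\asymp r^3$, which is impossible since $w$ has degree at most $2$ over $\CC(\tau)$. This proves the claim.

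Hence $r\asymp\tau^{-j}$ with $j=-1/(2n+1)>0$, and by \eqref{eq:strip}
\begin{equation}\label{eq:end}
U\asymp\tau^{3j},\qquad\theta^3\theta_{hh}\asymp\tau^{2+4j}.
\end{equation}
The function $\varphi$ is either constant, or has a pole at infinity whose leading term is algebraic. So by \eqref{eq:theta} these exponents are determined by algebraic conditions on $\cS$. They apply to the strips of $S$ for generic $z$, after a generic rotation. The expansions there are Puiseux series in $1/\tau$, possibly with logarithms in the lower terms, and their coefficients are holomorphic in $z$.

\emph{Step 2: $\eps\ne0$.} In the coordinates $(z,\tau)$ we have $D=\pd_\tau(\pd_z+\Phi\pd_\tau)$, where $\Phi$ is the $z$-derivative of $\tau$ at fixed $w$. The last equation in \eqref{eq:sc} becomes
\[
\Phi=-\eps\theta^3\theta_{hh}-h_z/h_\tau .
\]
The second term is $O(\tau^{1+j})$, so $\Phi\asymp\tau^{2+4j}$ by \eqref{eq:end}. It follows that $D^iU\asymp\tau^{3j+4ij}$ for all $i$. This contradicts $P(D)U=0$.

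\emph{Step 3: $\eps=0$.} Now $h$ is independent of $z$, and we take $w=h$ on all of $S$. The function $\alpha=\pd_z\log\tau_w$ is algebraic in $w$, and is nonconstant since $\alpha_w=m\omega$. As in Step 1, it has a pole over a point $w_0(z)$ with $w_0'\ne0$. By \eqref{eq:theta}, the $w$-data on a fixed generic strip continue, with $\rho\neq0$, along all paths avoiding a countable set. For a generic nearby $z$, one such path leads to the pole of $\alpha(z,\cdot)$. This contradicts Theorem~\ref{thm:prod}.
\end{proof}

\subsection{The radius of existence}

\begin{proposition}\label{prop:radius}
There are a polynomial $\cW$ in the $w$-derivatives of $R$, divisible by $\omega$ and not identically zero on $S$, and invariants $g_i$ of weights $j_i>0$, finite in number, with the following property. Let a surface of type $P$ satisfy the relations of $S$. Suppose that it is holomorphic with $\rho\ne0$ near $\{0\}\times\{|w|\le s\}$, where $s\le1$, and that $\rho(z,0)$ is constant. Put
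\[
M=2+\sup_{|w|\le s}|R(0,w)|,\qquad\delta=\Big(\frac{s\min(1,|\cW(0,0)|)}M\Big)^C,\qquad\lambda=\max_i\sup_{|w|\le\delta}|g_i(0,w)|^{1/j_i}.
\]
If $\delta>0$, the $z$-data continue to $|z|<\delta^C/\lambda$. For such $z$ and $|w|\le\delta/2$, the frame differs from its value at the origin by a bounded matrix, and each invariant of weight $j$ is $O(\delta^{-C}\lambda^j)$.
\end{proposition}

\begin{proof}
Call $\pd_z^iy$ and $\pd_z^iv$ for $i<k$, together with $\pd_z^iu_j$ for $i+j<k$, the \emph{state}. It is a vector of functions of $w$. Its $z$-derivative is a polynomial in the state and in
\[
\dot y=\pd_z^ky,\qquad\dot u_j=\pd_z^{k-j}u_j\quad(j<k).
\]
Differentiate \eqref{eq:surf} and the equations $\pd_z\pd_wu_j=\rho u_{j+1}$. Modulo polynomials in the state,
\begin{equation}\label{eq:top}
\dot y_w\equiv\rho\dot u_0+(\dot y\cdot v)u,\qquad\pd_w\dot u_j\equiv\rho\dot u_{j+1}\ \ (j<k-1),\qquad\pd_w\dot u_{k-1}\equiv0,
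\end{equation}
and
\[
\dot y\cdot y\equiv\dot u_0\cdot v\equiv0,\qquad(\dot y\cdot v)|_{w=0}\equiv0 .
\]
Applying $\pd_z^k$ to a relation gives its linearization, modulo $w$-derivatives of the state. By differentiating in $w$ and using \eqref{eq:top}, we turn all these constraints into linear equations for the values of $\dot y,\dot u_j$ at $w=0$.

A solution of the homogeneous equations with $\dot u_0\ne0$ is a tangent wave. One with $\dot u_0=0$ has $\dot y\cdot u=0$, so $\dot y$ is a constant multiple of $y$, and the condition at $w=0$ makes it zero. By Proposition~\ref{prop:waves}, some square subsystem has nonzero determinant on $S$. In the frame this determinant is a polynomial in the $w$-derivatives of $\beta,\gamma,\omega$. Let $\cW$ be its product with a large power of $\omega$.

Cramer's rule now expresses $\dot y,\dot u_j$ at $w=0$ through a finite jet of the state at $w=0$, and \eqref{eq:top} determines them for all $w$. So the state solves a holomorphic ordinary differential equation in a Banach space of bounded holomorphic functions on $|w|<\delta$. No derivatives are lost, because jets at $w=0$ are bounded functionals.

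Let the $g_i$ consist of $e$, the invariants that occur in the frame components of the state, and also $\rho$ if $P\neq t^k$. (In these components $\alpha=\int_0^w\beta_z\,dw$.) Dilate $z$ so that $\lambda=1$. Rotate and rescale so that $\rho=1$ and the frame is standard at the origin. Then $\eps$, the coefficients of $P$ and the state are bounded. Also $\omega$, $H$ and $\rho$ vary by bounded factors on $|w|\le\delta$. The vector field is thus $O(\delta^{-C})$ on a ball of radius $\delta^C$, and the assertions follow from Picard's theorem and Cauchy's inequalities.
\end{proof}

We note two features of the proof. It applies with any radius in $[\delta/2,\delta]$ in place of $\delta$. Also, the finite jets of the state at $w=0$ of any high order satisfy a closed rational system of ordinary differential equations.

\section{Polyharmonic Surfaces}\label{sec:poly}

\begin{theorem}\label{thm:poly}
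A polyharmonic $\eps$-surface with $\omega\not\equiv0$ is trivial. In particular there is no polyharmonic $\eps$-surface with $\eps\ne0$.
\end{theorem}

The second assertion follows from the first and Lemma~\ref{lem:flat}(1), and it contains Theorem~\ref{thm:main2}. Suppose that the first assertion is false. By Theorem~\ref{thm:ritt}(2) there is a counterexample $S$ whose set of identically vanishing invariants is maximal. Theorem~\ref{thm:ritt}(1) then yields two facts.
\begin{enumerate}
\item[(a)] Let $f$ be an invariant with $f\not\equiv0$ on $S$. Then on $S$ a power of each $g_i$ is a combination of derivatives of $f$ with invariant coefficients.
\item[(b)] The invariant $e$ satisfies a homogeneous monic equation whose coefficients are polynomials in $\omega^{-1}$ and the derivatives of $R$. This follows from Lemma~\ref{lem:flat}(2).
\end{enumerate}

\subsection{A bound of Schottky type}
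Let $\mathcal F$ be the field of ratios of invariants of equal weight on $S$.

\begin{lemma}\label{lem:integral}
The components of $R$ are integral over a subring of $\mathcal F$ generated by finitely many logarithmic derivatives $f_w/f$ of invariants and finitely many functions of $w$ alone.
\end{lemma}

\begin{proof}
By the valuative criterion, it suffices to consider an absolute value $|\cdot|$ on $\mathcal F$, with values in an ordered group and trivial on $\CC$, for which all such elements have size at most $1$. Then $|a_w|\le|a|$ for all $a\in\mathcal F$, and this persists when $\sqrt\omega$ is adjoined. We must show that $\mu=\max(|\beta|,|\gamma|,|\omega|^{1/2})$ is at most $1$. Suppose $\mu>1$, and write $\equiv$ for equality up to terms smaller than $\mu$.

After a diagonal change of basis, the matrix of $\pd_w$ in \eqref{eq:frame} has entries of size at most $\mu$. Its eigenvalues are
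\[
\gamma,\qquad\gamma\pm\sqrt{(\beta+\gamma)^2-2\omega}.
\]
Up to $\equiv$, these are the same in every basis in which the entries have size at most $\mu$. Indeed, by the Smith normal form a change of basis is a product of unimodular and diagonal matrices. Each of these alters the matrix by a conjugation and a term of size at most $1$.

We construct a second basis. Let $E_j\subset\CC^3$ be the span of the values of $u_j$, so that $E_{j+1}\subset E_j$ and $E_k=0$. Modulo $E_{j+1}$ we have $u_j=a(z)+b(w)$. A basis of $E_j/E_{j+1}$ over the meromorphic functions is given by an initial segment of $b',b'',\dots$, followed by an initial segment of $a',a'',\dots$, followed if necessary by $u_j$. Take the corresponding vectors $\rho^j\pd_w^iu_j$, $\nabla^i(\rho^ju_j)$ and $\rho^ju_j$, and divide each by a nonzero invariant of its weight.

In this basis $\pd_w$ is block triangular. Each diagonal block is $j\beta$ plus a matrix made of logarithmic derivatives and coefficients of the linear differential equation of $b'$. The blocks off the diagonal can be scaled to be small. Hence the eigenvalues are $\equiv j_1\beta,j_2\beta,j_3\beta$ with integers $j_i\ge0$.

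If $\eps\ne0$, then $\beta+2\gamma=e_w/e\equiv0$. Since $\gamma\equiv j_i\beta$ for some $i$, we get $\beta\equiv\gamma\equiv0$.

If $\eps=0$, then $\gamma-\omega_w/\omega$ depends on $w$ alone by \eqref{eq:GC}, so $\gamma\equiv0$. Taking the trace gives $(j_1+j_2+j_3)\beta\equiv0$. If all $j_i$ vanished, then $u=a(z)+b(w)$ and $a'\cdot v(w)=0$. As the values of $v$ span $\CC^3$, the surface would be trivial. So again $\beta\equiv0$.

In both cases all eigenvalues are $\equiv0$. Hence $\sqrt\omega\equiv0$ as well, a contradiction.
\end{proof}

Choose a small generic $w$-disc, and take it to be the unit disc. We may assume that on its closure the $w$-data and the finitely many functions of $w$ in Lemma~\ref{lem:integral} are holomorphic, that $\rho\neq0$ there, and that $\cW(z,0)\not\equiv0$. By Theorem~\ref{thm:prod}, $S$ extends to $\cX\times\{|w|<1\}$ with $\rho\ne0$, where $\cX$ is the $z$-leaf.

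\begin{lemma}\label{lem:schottky}
Take any $z$-disc in $\cX$ and dilate it to the unit disc. Let $N\geq2$, and suppose that $|\omega|\ge1/N$ and $\max|g_i|\ge1/N$ at some point of the bidisc of radius $\frac12$. Then $|R|\le C(\log N)^C$ on the bidisc of radius $0.7$. The constant does not depend on the disc.
\end{lemma}

\begin{proof}
Let $M(s)$ be $2$ plus the maximum of $|R|$ on the bidisc of radius $s$. Let $0.7\le s<s'\le0.9$, and put $N'=NM(s')/(s'-s)$. We use intermediate radii between $s$ and $s'$. We have $\alpha=\int_0^w\beta_z\,dw$. By Cauchy's inequalities and (b), each invariant $f$ times a suitable power of $\omega$ is a holomorphic function $F=O(N'^C)$. If $f\not\equiv0$, then (a) shows that $|F|\ge N'^{-C}$ somewhere in the bidisc of radius $0.6$. So Lemma~\ref{lem:log} applies to $F$ and to $\omega$, and bounds $f_w/f$.

By Lemma~\ref{lem:integral} and the subharmonicity of $|R|^\eta$,
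\[
M(s)\le C\big((s'-s)^{-1}\log N'\big)^C\le C(\log N)^C(s'-s)^{-C}M(s')^{1/2}.
\]
Now apply \eqref{eq:iter}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:poly}}
For $z\in\cX$ let $r(z)$ be the radius of the largest $z$-disc in $\cX$ about $z$. If $r=\infty$, Lemma~\ref{lem:schottky} applies to arbitrarily large discs with one value of $N$. Then $R$ is bounded, so $R_z=0$, contrary to Lemma~\ref{lem:flat}(2). Thus $r$ is finite.

Apply Proposition~\ref{prop:radius} at $z$ with $s=\frac12$, and put $W=\min(1,|\cW(z,0)|)$. It gives
\begin{equation}\label{eq:lower}
r(z)\lambda(z)\ge(W/M)^C .
\end{equation}
So Lemma~\ref{lem:schottky} applies to the disc of radius $r(z)$ with $N=(M/W)^C$. We obtain $M\le C(\log(M/W))^C$, and hence $M\le C(\log(2/W))^C$. Since $|\cW|\le M^C$, the functions
\[
\cW(z,0)\qquad\text{and}\qquad\cW(z,0)R(z,w)
\]
are bounded on $\cX\times\{|w|<\frac12\}$. If $\cX$ is conformally the plane, then $R_z=0$, which is again impossible.

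So $\cX$ is conformally the disc. By Fatou's theorem there is a boundary point at which both functions have nontangential limits, locally uniformly in $w$, and at which the limit of $\cW(z,0)$ is not zero. Let $z$ tend radially to this point. By the Schwarz lemma the $z$-disc of radius $r(z)/2$ lies in a hyperbolic ball of fixed radius about $z$. Hence the oscillation of $R$ in $z$ over this disc tends to zero. Meanwhile $W/M$ stays bounded below, and so does $|\omega|$ for $|w|\le\delta$. Cauchy's inequalities and (b) give $r(z)\lambda(z)\to0$, contradicting \eqref{eq:lower}. \qed

\section{Surfaces Far from the Origin}\label{sec:far}

We now fix a real surface $S$ with $P(D)x=0$ and $P(0)\ne0$, and assume that it is not contained in a sphere. It is neither minimal nor totally umbilic. So it is a $1$-surface with $\omega\not\equiv0$, and $x\cdot x$ is nonconstant. Section~\ref{sec:ode} applies to it, and also with $z$ and $w$ exchanged, which gives a second polynomial $\overline\cW$.

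\subsection{Starting points}

\begin{proposition}\label{prop:radius2}
In Proposition~\ref{prop:radius}, let $\eps=1$, $\rho(z,0)=1$ and $|v|\le\delta^{-1}$ for $|w|\le\delta$. Then the $z$-data continue to $|z|<\delta^C$, and are bounded there by $\delta^{-C}$.
\end{proposition}

\begin{proof}
In the equation $P(D)u=0$, written in the frame, replace $\rho$ by an unknown with logarithmic derivatives $\alpha$ and $\beta$. The solutions on which this unknown vanishes are polyharmonic, hence trivial by Theorem~\ref{thm:poly}. By Theorem~\ref{thm:ritt}, a power of each $g_i$ is $\rho$ times an invariant. Let $\lambda(s)\ge1$ be defined like $\lambda$, with radius $s\in[\delta/2,\delta]$. Then
\[
\lambda(s)\le(s'-s)^{-C}\lambda(s')^{1-c}\qquad(s<s'),
\]
so $\lambda(\delta/2)\le\delta^{-C}$ by \eqref{eq:iter}. In particular $H^2=e/\rho$ and $f_+=H^2v$ are $O(\delta^{-C})$. By \eqref{eq:frame}, $f_0$ and $f_-$ are combinations of $w$-derivatives of $f_+$ with coefficients $O(\delta^{-C})$. The result follows from Proposition~\ref{prop:radius}.
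\end{proof}

At each point of $S$ choose coordinates with $\rho=1$ on both axes. Let $\mathcal V$ be the Zariski closure of the resulting jets of $x$, of a fixed high order. We may choose $\cW$ and $\overline\cW$ to be generically nonzero on $\mathcal V$. By the remark after Proposition~\ref{prop:radius}, both sets of data are determined from the jet by rational ordinary differential equations.

The function $x\cdot x$ is nonconstant on $\mathcal V$. So it tends to infinity along a branch of an algebraic curve in $\mathcal V$, which can be chosen outside any given hypersurface. On such a branch every nonzero rational function has polynomial size. Using Lemma~\ref{lem:local}, we obtain for all large $\Lambda$ a complex surface with the following properties.
\begin{itemize}
\item It satisfies $P(D)x=0$ and the relations of $S$ in both variables.
\item It is holomorphic and bounded by $\Lambda^C$ on a bidisc of radius $\Lambda^{-C}$, in coordinates $(Z,W)$ with $\rho=1$ on the axes.
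\item At the origin $x=x_0$ with $|x_0\cdot x_0|=\Lambda^2$. There $\cW$, $\overline\cW$ and $\det(v,v_W,v_{WW})$ have modulus at least $\Lambda^{-C}$.
\end{itemize}
These properties persist, with a larger $C$, under rotations of norm $\Lambda^{O(1)}$. We always have $|x_0|\ge\Lambda$. Put $L=\log\Lambda$. In what follows, the exponent $c$ in $\Lambda^{-c}$ depends only on $P$, and $\Lambda$ is large in terms of all other constants.

\subsection{Approximate separation of variables}

\begin{lemma}\label{lem:interior}
Suppose that $P(D)x=0$ on the unit bidisc, with $|x-x_0|\le4$ and $|\rho|\ge\exp(-L^{21})$. Then at the center
\[
|\rho|+|x_{zw}|\le\Lambda^{-c},\qquad|K|\le C,\qquad|R|\le L^C .
\]
\end{lemma}

\begin{proof}
We shrink the bidisc by fixed factors as needed. Multiplied by $\rho^{3k}$, the equation expresses $\rho^{3k}P(0)x$ as a polynomial in derivatives of $x$. Hence $|\rho|\le\Lambda^{-c}$.

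Take any unitary rotation for which $|Y|\gg|y|$ and $|V|\gg|v|$ at the center. Lemma~\ref{lem:log} applies to $\rho$, $Y$ and $V$ with $\log N\ll L^{21}$. By \eqref{eq:sc3} and subharmonicity, $R$ and $K$ are $O(L^C)$. Moreover, outside a set of measure $o(1)$, the derivatives of $\log\rho,\log Y,\log V$ of any fixed order are $O(L^C)$.

On every solution of the polyharmonic scalar system we have $AB=0$ and $\mathcal E(K)=0$. If $A=B=0$, this is \eqref{eq:liou}. Otherwise Theorem~\ref{thm:poly} and \eqref{eq:GC} give $e=K=0$. As in Proposition~\ref{prop:radius2}, powers of $AB$ and $\mathcal E(K)$ are therefore multiples of $\rho$ in the scalar system for $P$. So $\mathcal E(K)$ and $Y_w^2=ABYV$ are $O(\Lambda^{-c})$ outside the small set. They are holomorphic and $O(L^C)$, so the bound holds on a smaller bidisc. Three suitable rotations give the bound for $x_{zw}$.

Finally, suppose that $K$ is unbounded at the center as $\Lambda\to\infty$. Rescale at a maximum of $|K|$ times the squared distance to the boundary. In the limit we get a bounded nonzero entire solution of $\mathcal E(K)=0$. It is constant by Liouville's theorem, which is absurd.
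\end{proof}

Put $Q=\exp(L^4)$ and
\[
q(z)=L^{-6}(\re z)^2+(\im z)^2,\qquad E_t=\{q<t^2\}\qquad(0<t\le1).
\]
A \emph{$z$-path of size $t$} is a holomorphic map from $E_t$ to the $Z$-leaf, sending $0$ to the origin, along which
\[
|x-x_0|\le1,\qquad|u_j|\le Q,\qquad Q^{-1}\le|dZ/dz|\le Q .
\]
A $w$-path is defined in the same way. The \emph{initial} paths are $Z=\Lambda^{-C_0}z$ and $W=\Lambda^{-C_0}w$, with $C_0$ so large that $|x-x_0|\le\Lambda^{-1}$ on them.

\begin{lemma}\label{lem:paths}
Fix $t$. The data along a $z$-path and a $w$-path of size $t$ extend to a surface on $E_{t/2}\times E_{t/2}$, on which
\[
|x-x_0|\le4,\qquad|\rho|+|x_{zw}|\le\Lambda^{-c},\qquad|R|\le L^C .
\]
\end{lemma}

\begin{proof}
Let $\mu\le0.8t^2$ be maximal such that on
\[
\Omega=\{d>0\},\qquad d=\mu-q(z)-q(w),
\]
the surface is holomorphic, with $|x-x_0|<4$ and $|\log|\rho||<L^{20}$. By Lemma~\ref{lem:local}, $\mu\ge Q^{-C}$. It suffices, by Lemma~\ref{lem:interior}, to show that $\mu=0.8t^2$.

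A point of $\Omega$ is the center of a bidisc in $\Omega$ with radii
\[
d_z=\frac{cd}{\sqrt{q(z)}+\sqrt d},\qquad d_w=\frac{cd}{\sqrt{q(w)}+\sqrt d}.
\]
Where $d\ge Q^{-C}$, for any fixed $C$, Lemma~\ref{lem:interior} gives
\begin{equation}\label{eq:mixed}
|\rho|+|x_{zw}|\le\frac{\Lambda^{-c}}{d_zd_w},\qquad|K|\le\frac C{d_zd_w}.
\end{equation}
The integral of $(d_zd_w)^{-1}$ over the part $d\ge Q^{-C}$ of a radial rectangle is $O(L^{14})$. So \eqref{eq:volt} gives $|u_j|\le4Q$ on this part of $\Omega$.

We next extend the surface beyond $\overline\Omega$. Let $d_1=Q^{-C_1}$ with $C_1$ large. At a point $(z_1,0)$ with $d=d_1$ we have $|v(z_1,w)|\ll d_1^{-1/2}$ for $|w|\le d_1^{3/4}$, by Cauchy's inequality. Lemma~\ref{lem:local} applies there, and reaches past the boundary. Thus $y,v,u_j$ are $O(Q^C)$ within distance $Q^{-C}$ of the $z$-axis, and likewise near the $w$-axis.

Elsewhere, let $T=(T^z,T^w)$ be the unit complex tangent to the level set of $d$. Both of its components are at least $Q^{-C}$ in modulus. Cauchy's inequality on a disc of radius $c\sqrt d$ gives $x_T\ll d^{-1/2}$. Since $x_T\cdot x_T=2T^zT^w\rho$, we obtain $\rho\ll Q^C/d$ throughout $\Omega$. By \eqref{eq:volt}, $y,v\ll Q^C\log(1/d)$ for $d\geq Q^{-C_2}$, with $C$ independent of $C_2$. For large $C_2$ we may therefore apply Lemma~\ref{lem:local} at the points with $d=Q^{-C_2}$, on thin neighborhoods of the two radial segments leading past the boundary. This extends the surface, with bounds $Q^C$, to $d>-Q^{-C}$.

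By Proposition~\ref{prop:zeros}, $\rho\ne0$ on the larger domain. Harnack's inequality then gives $K=O(Q^C)$ on $\Omega$, and $x_{zw}=O(Q^C)$ as well. So a layer $d<Q^{-C_3}$, with $C_3$ large, contributes negligibly to the integrals of $x_{zw}$ and $K$ over radial rectangles. By \eqref{eq:mixed}, on $\overline\Omega$ we have $|x-x_0|\le3$ and $\log|\rho|=O(L^{14})$. Thus $\mu$ can be increased unless it equals $0.8t^2$.
\end{proof}

\subsection{Long paths}

\begin{lemma}\label{lem:escape}
Suppose that the initial $w$-path, restricted to a fixed size $t$, is a $w$-path. Then there is a $z$-path of size $1$, with $|u_j|\le\exp(L^2)$, which has $|x-x_0|\ge\frac12$ at a real point $z=O(L^2)$.
\end{lemma}

\begin{proof}
Put $Q_0=\exp(L^2)$. Consider the component of the origin in the part of the $Z$-leaf where $|x-x_0|<1$, $|u_j|<Q_0$ and $|Z|<Q_0$. Uniformize it by $|\zeta|<1$, with $\zeta=0$ at the origin. Put
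\[
\varrho=(1-|\zeta|^2)\,|dZ/d\zeta|\le2Q_0,\qquad G=n\log|\cW(Z,0)|-\log\varrho,
\]
where $n$ is a large constant chosen below. Then $\varrho(0)\ge\Lambda^{-C}$ and $G(0)\ge-2L^2$.

The function $G+\log(1-|\zeta|^2)$ is subharmonic. So from any point we can move a hyperbolic distance $1$ and increase $G$ by an absolute constant. Starting at $\zeta_0=0$, we get a chain $\zeta_0,\zeta_1,\dots$. We show by induction that, as long as $|x-x_0|<\frac12$ along the chain,
\begin{equation}\label{eq:chain}
\varrho(\zeta_i)\ge Q_0^{-1},\qquad G(\zeta_i)\le2L^2 .
\end{equation}
The second inequality limits the chain to $O(L^2)$ steps.

Assume \eqref{eq:chain} for $i<j$, so that $j=O(L^2)$. The function $dZ/d\zeta$ has no zeros. Harnack's inequality gives $\varrho\ge Q_0^{-C_1}$, with $C_1$ absolute, on the hyperbolic balls of radius $2$ about these $\zeta_i$. Let $\Sigma$ be the union of the balls with its holes filled in. By the maximum principle $\log|dZ/d\zeta|=O(L^2)$ on $\Sigma$. Map the strip $|\im z|<2$ conformally onto $\Sigma$, sending $0$ to $0$ and a real point $z_j$ to $\zeta_j$. Then $z_j=O(L^2)$ by the Schwarz lemma. By Koebe's distortion theorem the logarithm of the modulus of the derivative is $O(L^3)$ on $E_1$. So we have a $z$-path of size $1$ through $\zeta_j$. If $|x-x_0|\geq\frac12$ at $\zeta_j$, we are done.

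Otherwise apply Lemma~\ref{lem:paths} to this path and the initial $w$-path. It shows that at $\zeta_j$ the quantities $Z$, $v$ and $R$ are $O(\Lambda^C)$, on a $W$-disc of radius $\Lambda^{-C}$. In particular $|\cW|\le\Lambda^C$. On the other hand $G(\zeta_j)\ge-2L^2$ gives
\[
|\cW|\ge Q_0^{-(C_1+2)/n}.
\]
Choose $n$ so large that Proposition~\ref{prop:radius2} now continues the data to a $Z$-disc of radius $Q_0^{-1/4}$, with bounds $Q_0^{1/4}$. The concentric disc of radius $Q_0^{-3/4}$ lies in our component. Hence $\varrho(\zeta_j)\ge Q_0^{-1}$ and $G(\zeta_j)\le L^2+O(L)$, which completes the induction.
\end{proof}

\section{Proof of Theorem~\ref{thm:main1}}\label{sec:proof}

(1) After a translation and a rescaling of the variable of $P$, we have $P(D)x=0$ with $P(0)\ne0$. Suppose that $x(M)$ is not contained in a sphere, and take the complex surfaces of Section~\ref{sec:far}. We shall rotate them repeatedly by elements of $\SO(3,\CC)$. The number $N$ of rotations will not depend on $\Lambda$, and each will have norm $\Lambda^{O(1)}$.

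\emph{Claim 1.} Let $\mathcal P$ be a family of $z$-paths and $w$-paths of size $t$, which contains one of each kind from Lemma~\ref{lem:escape}. Then there is a rotation after which $|x-x_0|\le\Lambda^{-c}$ on $E_{t/2}$, for every path in $\mathcal P$.

Apply Lemma~\ref{lem:paths} to any $z$-path and any $w$-path in $\mathcal P$. It gives $y(z,w)=y(z,0)+O(\Lambda^{-c})$ and $v(z,w)=v(0,w)+O(\Lambda^{-c})$, and therefore
\[
y(z,0)\cdot v(0,w)=O(\Lambda^{-c})\qquad(z,w\in E_{t/2}).
\]
For null vectors $a$ and $b$, the quantity $|a\cdot b|/(|a||b|)$ is comparable to the squared distance between the lines $\CC a$ and $\CC b$. The paths from Lemma~\ref{lem:escape} provide values of $y$ and of $v$ with norm $\gg L^{-2}$. It follows that all the vectors $y(z,0)$ and $v(0,w)$ lie within $\Lambda^{-c}$ of a single null line $\CC a$. After decreasing $c$, the same is true of $x-x_0$ on all the paths.

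The vectors $a$, $a\times\bar a$ and $\bar a$ are orthogonal for the Hermitian norm. The rotation that multiplies them by $\Lambda^{-c/2}$, $1$ and $\Lambda^{c/2}$ has the required property, with a smaller $c$. This proves Claim 1.

Start with the two initial paths and $t=1$. In each round, add a $z$-path and a $w$-path from Lemma~\ref{lem:escape}, apply Claim 1, and halve $t$. The old paths remain paths, since the rotations change $|u_j|$ only by powers of $\Lambda$. Let $\mathcal K_i$ be the balanced convex hull of the following values of $x-x_0$: those on the initial $w$-path for $|w|\le2^{-N-1}$, and those at the points given by Lemma~\ref{lem:escape} in the first $i$ rounds. All these points lie in $E_{2^{-N}}$.

\emph{Claim 2.} For $1\le i<N$ we have $\operatorname{vol}\mathcal K_{i+1}\gg\Lambda^c\operatorname{vol}\mathcal K_i$.

Rotations preserve volume. After round $i$, the set $\mathcal K_i$ lies in the ball of radius $\Lambda^{-c}$. Round $i+1$ adds a point of norm at least $\frac12$. This proves Claim 2.

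The lower bound on $\det(v,v_W,v_{WW})$ gives $\operatorname{vol}\mathcal K_1\gg\Lambda^{-C}$, with $C$ independent of $N$. But $\mathcal K_N$ lies in the unit ball. For $N>1+C/c$ and large $\Lambda$, this contradicts Claim 2. So $x(M)$ lies in a sphere, and it is open there because $x$ is an immersion.

(2) On a closed surface harmonic functions are constant, so all the $\lambda_i$ are nonzero. Part (1) applies with $P(t)=\prod(t-\lambda_i)$, and $x(M)$ is both open and closed in the sphere. \qed

\appendix

\section{Solutions Depending on One Variable}\label{sec:app}

This appendix supplies the result used in Theorem~\ref{thm:prod}. Its proof uses Proposition~\ref{prop:zeros}, but nothing later.

\begin{proposition}\label{prop:A}
Let $(\rho,Y,V)$ be a solution of the polyharmonic scalar system which depends only on $r=z+w$, with $V=Y$ or $V=1$. Put $\theta=\sqrt\rho$. Then either $\theta''=0$, or $V=1$ and both $\theta'/\theta$ and $Y'/\rho$ are nonzero constants.
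\end{proposition}

\begin{proof}
Suppose $\theta''\ne0$. Equation \eqref{eq:sc2} says that $\theta'/\sqrt{YV}$ is constant, and we normalize it to be $1$. Put $a=\theta'/\theta=1/\kappa$ and $\sigma=w-z$. By \eqref{eq:sc} there are two cases:
\begin{align*}
&\text{(I)}&V&=Y=\theta',&U&=\theta''/\theta^2,&g+h&=\sigma,\\
&\text{(II)}&V&=1,\ Y=\theta'^2,&U&=2\theta'\theta''/\theta^2,&g+h&=\sigma+r-\kappa .
\end{align*}
The functions $U$, $U(g+h)$ and $4Ugh=U((g+h)^2-\kappa^2)$ are annihilated by $D^k$, where $D=\theta^{-2}(\pd_r^2-\pd_\sigma^2)$. In case (II),
\[
U=2a(a'+a^2),\qquad\tfrac12U(g+h)=wU-J,\qquad J=a'+a^2 .
\]
Give $a^{(i)}$ weight $i+1$. The equation for $U$ in case (I), and that for $wU-J$ in case (II), has the form $a^{(2k+1)}=$ a weighted homogeneous polynomial in lower derivatives. It defines a polynomial vector field $\xi$ on $\CC^{2k+1}$.

Let $\cZ$ be the Zariski closure of our trajectory and its dilates. It is an irreducible cone invariant under $\xi$, and all its points satisfy the three equations. An invariant ray of $\cZ$ corresponds either to $\theta=r^n$ with $n\ne0$, or to a constant $a\neq0$. We call a ray of the second kind \emph{stationary}.

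\emph{Step 1: $\theta=r$ does not occur.} The components of $y,v,u_j$ are polynomials in $\sigma$ of degree at most $2$. Their coefficients solve a polynomial system of ordinary differential equations in $r$. For $\theta=r$ the solution is entire. Nearby points of $\cZ$ with $\theta''\ne0$ would therefore give holomorphic surfaces on which $\rho$ vanishes along a line $r=\mathrm{const}$, by Hurwitz's theorem. This contradicts Proposition~\ref{prop:zeros}.

\emph{Step 2: $\theta=r^n$ with $n\ne0,1$ does not occur.} Put $t=-2n-2$, so that $Dr^s=s(s-1)r^{s+t}$. Up to a constant, the part of $Ugh$ that is even in $\sigma$ equals $\sigma^2r^{s_0-2}-b_0r^{s_0}$. Here $(s_0,b_0)=(-n,n^{-2})$ in case (I), and $(s_0,b_0)=(-1,2/n-1)$ in case (II). Its image under $D^j$ is $a_j\sigma^2r^{s_j-2}-b_jr^{s_j}$, where $s_j=s_0+jt$, $a_0=1$ and
\[
a_{j+1}=(s_j-2)(s_j-3)a_j,\qquad b_{j+1}=s_j(s_j-1)b_j+2a_j .
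\]
Some $s_j$ must equal $2$ or $3$. Hence $0<t\le4$ and $n<-1$, and $a_j=0$ once $s_j>3$. We obtain a contradiction by showing that $b_j>0$ for all $j\geq2$.

In case (I) we have $s_0>1$ and $b_0>0$. In case (II) we have $-3<b_0<-1$, so $b_1/a_1\in(-\frac13,0)$. As $-1<s_1\le3$, this gives $b_2>0$. For $j\geq1$ the recursion shows successively that $0<b_{j+1}/a_{j+1}<1$ while $s_j\le0$, and that $0<b_{j+1}/a_{j+1}<2$ while $s_j\le1$.

In both cases positivity persists while $1\le s_j\le2$, since then $a_j>0$. When $2<s_j\le3$ we have $|a_{j+1}|\le|a_j|/4$ and $s_j(s_j-1)>2$. So from the first such step onwards $b_{j+1}>0$ and $b_{j+1}\ge8|a_{j+1}|$.

\emph{Step 3: the stationary ray.} In case (I) it does not lie in $\cZ$, since no power of $D$ annihilates $U=\exp(-r)$. In case (II) we linearize at $a=1$, where $U=2$ and $J=1$. The variations $\dot U$ and $w\dot U-\dot J$ must be annihilated by a power of $D=\exp(-2r)\pd_z\pd_w$.

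For $\dot a=\exp(\nu r)$ we have $\dot U=2(\nu+3)\dot a$ and $\dot J=(\nu+2)\dot a$, which forces $\nu\in\{0,2,4,\dots\}$. For $\dot a=r$ we have $D(w\dot U-\dot J)=6\exp(-2r)$, which is excluded. So on the Zariski tangent space of $\cZ$, the linearization of $\xi$ has a simple zero eigenvalue along the ray, and its other eigenvalues are positive. Near the ray every trajectory in $\cZ$ therefore converges to it as $r\to-\infty$. The limit of $a$ is a holomorphic first integral $I$ of weight $1$ with no zeros.

\emph{Step 4: Bott's argument.} If $\dim\cZ=1$, our solution is an invariant ray, and the proposition follows from Steps 1--3. Suppose $\dim\cZ=l+1\geq2$, and let $\mathbf e$ be the weighted Euler field. Off the stationary ray, $\xi$ and $\mathbf e$ are independent on $\cZ\setminus\{0\}$. A partition of unity gives a smooth $\CC^*$-invariant $(1,0)$-form $\vartheta$ near $\cZ\setminus\{0\}$ with $\vartheta(\mathbf e)=1$, and with $\vartheta(\xi)=0$ on $\cZ$. Near the stationary ray we take $\vartheta=d\log I$.

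The form $\bar\pd\vartheta$ descends to the weighted projective variety $\mathbb P\cZ$. Its contraction with $\xi$ vanishes on the smooth locus, so $(\bar\pd\vartheta)^l=0$. But $\vartheta$ differs from $\pd\log$ of a weighted squared norm by a form that descends to $\mathbb P\cZ$. By Stokes' theorem, $\int_{\mathbb P\cZ}(\bar\pd\vartheta)^l$ is then a nonzero multiple of the degree of $\mathbb P\cZ$. This is a contradiction.
\end{proof}

\end{document}
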